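\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\aLP}{\alpha_{\mathrm{LP}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Bin}{Bin}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\numberwithin{equation}{section}

\begin{document}
\title{Sharp threshold for refuting the Ising perceptron}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Take about $\alpha N$ random half cubes $\{\sigma\in\{-1,1\}^N: x\cdot\sigma\ge\kappa\sqrt N\}$. For $\kappa=0$ their intersection becomes empty at $\alpha\approx0.833$. From which density on can this be certified? We prove that sum-of-squares refutation has a sharp threshold of its own, at $\alpha=2$. Above it, linear programming finds a refutation of degree one. Below it, there is no refutation of degree $N/(\log N)^{20}$. For every margin $\kappa$ the threshold is explicit and equals that of the linear programming relaxation; for $\kappa<0$ it is infinite.
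\end{abstract}

\section{Introduction}
Let $\Sigma_N=\{-1,1\}^N$, fix $\kappa\in\R$, and attach to each $x\in\Sigma_N$ the half cube
\[
H(x):=\{\sigma\in\Sigma_N: g_x(\sigma)\ge0\},\qquad g_x(\sigma):=\frac{x\cdot\sigma}{\sqrt N}-\kappa .
\]
Fix $\alpha>0$, and let $\omega\subset\Sigma_N$ contain each point independently with probability $p=\alpha N2^{-N}$. The \emph{Ising perceptron under Bernoulli disorder} asks whether
\begin{equation}\label{eq:empty}
\bigcap_{x\in\omega}H(x)=\varnothing .
\end{equation}
Xu \cite{Xu} proved that this event has a sharp threshold. When \eqref{eq:empty} fails, a single point of the cube shows it. When \eqref{eq:empty} holds, it is much less clear how to verify it for the given $\omega$. We study this question in the sum-of-squares proof system, which contains the usual linear, spectral and semidefinite relaxations. Write $g_J:=\prod_{x\in J}g_x$.

\begin{defn}\label{def:ref}
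A refutation of degree $d$ of a set $W\subset\Sigma_N$ is an identity
\begin{equation}\label{eq:ref}
\sum_{J\subset W,\ |J|\le d}g_J(\sigma)S_J(\sigma)=-1\qquad\text{for all }\sigma\in\Sigma_N,
\end{equation}
where each $S_J$ is a sum of squares of multilinear polynomials of degree at most $d$.
\end{defn}
No bound is placed on the coefficients. A refutation of $\omega$ implies \eqref{eq:empty}, and searching for one is a semidefinite program of size $N^{O(d)}$. Conversely, \eqref{eq:empty} always has a refutation of degree $N$, built from the indicators of the points.

Let $Z$ be a standard Gaussian variable, write $\|f\|^2=\E f(Z)^2$, and define
\begin{equation}\label{eq:aLP}
\aLP(\kappa):=\sup_{f:\R\to[-1,1],\ \|f\|>0}\ \frac{\big(\E[Zf(Z)]\big)^2}{\E(\kappa+\|f\|Z)_+^2}.
\end{equation}
This is finite for $\kappa>0$. Truncating $f(z)=\epsilon z$ at $\pm1$ and letting $\epsilon\to0$ shows that $\aLP(\kappa)=\infty$ for $\kappa<0$ and, together with the Cauchy--Schwarz inequality, that $\aLP(0)=2$. Our main result locates the refutation threshold at every margin.

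\begin{thm}\label{thm:main}
Fix $\kappa\in\R$ and $\alpha>0$. The following hold with probability tending to one as $N\to\infty$.
\begin{enumerate}
\item[(i)] If $\alpha>\aLP(\kappa)$, then $\omega$ has a refutation of degree $1$, which can be found by linear programming.
\item[(ii)] If $\alpha<\aLP(\kappa)$, then $\omega$ has no refutation of degree at most $N/(\log N)^{20}$.
\end{enumerate}
\end{thm}
Thus the degree needed jumps from $1$ to $N^{1-o(1)}$ at a single density. For $\kappa=0$, the intersection is empty well before $\alpha=2$, yet up to that density the sum-of-squares hierarchy needs programs of size $\exp(N^{1-o(1)})$ to see it, essentially the cost of exhaustive search. For $\kappa<0$ the same is true at every fixed density above the capacity. We have not optimized the exponent $20$.

\subsection{Ising perceptron}
Krauth and M\'ezard \cite{KM} predicted the threshold for \eqref{eq:empty}, which is $\alpha\approx0.833$ at $\kappa=0$. For Gaussian patterns this value was established by Ding and Sun \cite{DS} and Huang \cite{Hu}, under numerical conditions for which Shmalo \cite{Sh} has given a computer-assisted verification. Nakajima and Sun \cite{NS} extended the sharp threshold of \cite{Xu} and proved its universality. More recently, a variational formula for the free energy was obtained in \cite{OA}, and the isolation of typical solutions in \cite{GL}. The upper bounds on the capacity in this line of work do not produce certificates.

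Computational work on the model has concentrated on finding a solution below the capacity; see \cite{KR,ALS,GKPX,LSZ}. Certification has been studied for the symmetric variant by Venkat \cite{Ve}. As he notes, it follows from \cite{GJJPR} that for Gaussian patterns and $\alpha<1$, sum-of-squares of degree $N^{\Omega(1)}$ cannot refute the equations $x\cdot\sigma=0$. This route stops at $\alpha=1$, where the equations cease to have nonzero real solutions. Venkat also shows that lattice methods beat sum-of-squares at exponentially small margins. Theorem \ref{thm:main} concerns one proof system and makes no claim about all algorithms.

The number $\aLP(\kappa)$ is the capacity of the relaxation in which $\sigma$ ranges over $[-1,1]^N$ and is not zero. It is classical: the value $2$ is Cover's \cite{Co}, and positive margins were treated for Gaussian patterns by Stojnic \cite{Sto}. The main content of Theorem \ref{thm:main} is therefore part (ii).

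\subsection{Sum-of-squares lower bounds}
For sparse random constraint satisfaction problems, lower bounds of linear degree are known \cite{Gr,Sc,KMOW}. For dense problems the main tool is \emph{pseudo-calibration} \cite{BHKKMP}: one finds a planted model that polynomials of low degree cannot detect, truncates its likelihood ratio, and proves that the resulting moment matrix is positive semidefinite. The last step is usually done by expanding in graph matrices. This gave degree $N^\delta$, for some $\delta>0$, for the Sherrington--Kirkpatrick model \cite{GJJPR}, and superconstant degree for non-Gaussian component analysis \cite{DKPP}. Our planted model uses the moment matching of \cite{DKS}, in the spirit of the quiet planting of \cite{BKW}.

We prove positivity by sprinkling. Let points arrive at rate one, with law $\mu$ on a finite set, and let $\xi_t(x)$ count the arrivals at $x$ by time $t$. For a function $\ell\ge0$ put $\psi=\ell-1$, and define $L^\ell_{t,k}$ by
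\begin{equation}\label{eq:gen}
\sum_{k\ge0}z^kL^\ell_{t,k}=e^{-zt\mu(\psi)}\prod_x\big(1+z\psi(x)\big)^{\xi_t(x)} .
\end{equation}
At $z=1$ this is the likelihood ratio of the process with intensity $\ell\mu$, and $L^\ell_{t,k}$ is its component in the $k$-th Poisson chaos. Each $L^\ell_{t,k}$ is a martingale in $t$, and
\begin{equation}\label{eq:orth}
\E\big[L^\ell_{t,k}L^{\ell'}_{t,k'}\big]=\one_{\{k=k'\}}\,\frac{t^k}{k!}\,\mu(\psi\psi')^k .
\end{equation}
For a random matrix $F$ write $\|F\|_q^q=\E\tr(FF^*)^{q/2}$. If $F$ is symmetric, $F_-$ denotes its negative part, so that $F=F_+-F_-$.

\begin{proposition}\label{prop:sprinkle}
There are absolute constants $c_0,C_0>0$ with the following property. Let $\pi$ be a probability measure on a finite set. For each $\sigma$ in that set, let $\ell_\sigma\ge0$ be a function and $\Phi_\sigma$ a positive semidefinite $R\times R$ matrix. For $D\ge2$ put $K_t=\sum_\sigma\pi(\sigma)\Phi_\sigma\sum_{k\le D}L^{\ell_\sigma}_{t,k}$. Then for all $t>0$,
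\[
\|(K_t)_-\|_2\le C_0R^4\exp\Big(-\frac{c_0D}{(\log D)^2}\Big)\,\|K_{C_0t}\|_2 .
\]
\end{proposition}
Links between polynomials of low degree and semidefinite programs go back to \cite{LRS,HKPRSS}. The closest argument we know of is due to Kothari and Lin \cite{KL}. They split a noisy positive semidefinite function on the cube into squares and remainders, along geometrically growing degree thresholds, and our decomposition in Section \ref{sec:sprinkle} is of the same kind. Noise would destroy the hard constraints of the perceptron, so we smooth by adding constraints instead. In particular, $\ell_\sigma$ is allowed to vanish.

We also need the spread lemma of Frankston, Kahn, Narayanan and Park \cite{FKNP}; see also \cite{PP}.
\begin{thmx}[\cite{FKNP}]\label{thm:spread}
There is an absolute constant $C_1$ with the following property. Let $\nu$ be the law of a random subset $W$ of a finite set, with $|W|\le h$, where $h\ge2$. Suppose that $\nu(W\supset A)\le q^{|A|}$ for every set $A$. Then a random set which includes each element independently with probability $\min(1,C_1q\log h)$ contains a member of $\supp\nu$ with probability at least $1/2$.
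\end{thmx}

\section{Proof Outline}
This section sets out the steps of the proof of Theorem \ref{thm:main}(ii), and defers the longer arguments. Part (i) is proved in Section \ref{sec:LP}.

For $\kappa\ge0$, planting a solution in the obvious way gives the patterns a nonzero mean, which is easy to detect. We start instead from a point $m$ of the solid cube that satisfies all constraints with some slack. A vertex $\sigma$ is then a solution as soon as no $x\cdot(\sigma-m)$ is too negative. However small the slack, a random variable can respect this lower bound and still have mean $0$ and variance $1$, by being very large with small probability. Planting such a law in the direction $\sigma-m$ is invisible in low degree. Two obstacles remain: a refutation may have enormous coefficients, and $m$ depends on $\omega$.

We assume $\alpha<\aLP(\kappa)$ and take $N$ large. Constants $c,C$, and those implied by $O(\cdot)$, depend only on $(\alpha,\kappa)$ and may change from line to line. ``With high probability'' means with probability tending to one. Set
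\begin{equation}\label{eq:par}
\begin{gathered}
d=\Big\lfloor\frac N{(\log N)^{20}}\Big\rfloor,\qquad n=\Big\lfloor\frac N{(\log N)^{17}}\Big\rfloor,\qquad D=\Big\lfloor\frac N{(\log N)^{13}}\Big\rfloor,\\
B=\exp\Big(\frac N{(\log N)^{16}}\Big),\qquad t=N(\log N)^3 .
\end{gathered}
\end{equation}

\subsection{Existence of fractional solutions}
Let $G_Q=\{-1+(2j-1)/Q:1\le j\le Q\}$. For $V\subset[N]$, let $x_V$ be the restriction of $x$ to $V$.
\begin{lemma}\label{lem:centre}
There exist $s\in(0,1)$ and an integer $Q\ge2$, depending only on $(\alpha,\kappa)$, such that the following holds with high probability. For every $V\subset[N]$ with $|V|=N-n$ there is $m\in G_Q^V$ such that
\[
\omega\subset\Omega_{V,m}:=\{x\in\Sigma_N: x_V\cdot m\ge(\kappa+3s)\sqrt N\}.
\]
\end{lemma}
The proof is in Section \ref{sec:LP}. We fix $s$ and $Q$ from now on.

\subsection{Bounding the coefficients}
By giving up a few coordinates and some of the slack, we can control the size of a refutation.
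\begin{defn}
For $V\subset[N]$ and $\sigma\in\{-1,1\}^V$ let $g'_x(\sigma)=x_V\cdot\sigma/\sqrt N-\kappa-2s$. A $V$-refutation of $W$ is an identity \eqref{eq:ref} of degree $d$ on $\{-1,1\}^V$, with $g'$ in place of $g$, in which the averages of the $S_J$ over $\{-1,1\}^V$ sum to at most $B$.
\end{defn}
\begin{lemma}\label{lem:bounded}
With high probability, if $\omega$ has a refutation of degree $d$, then it has a $V$-refutation for some $V$ with $|V|=N-n$.
\end{lemma}
The proof is in Section \ref{sec:bounded}.

\subsection{Making the fractional solution deterministic}
Fixing $m$ means conditioning on an event of exponentially small probability. The spread lemma lets us trade this conditioning for extra constraints. Let $\xi_t$ be the Poisson process with $\mu$ uniform on $\Sigma_N$.
\begin{lemma}\label{lem:core}
Fix $\delta>0$, and suppose that $\omega$ has a refutation of degree $d$ with probability at least $\delta$. If $N$ is large depending on $\delta$, then there are deterministic $V$ with $|V|=N-n$, $m\in G_Q^V$ and $W_0\subset\Omega_{V,m}$ with $|W_0|\le CN/\log\log N$ such that
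\[
\P\big(W_0\cup(\supp\xi_t\cap\Omega_{V,m})\text{ has a $V$-refutation}\big)\ge1/2 .
\]
\end{lemma}
\begin{proof}
Let $\mathcal B_{V,m}$ be the family of sets $W\subset\Omega_{V,m}$ with $|W|\le2\alpha N$ that have a $V$-refutation. By Lemmas \ref{lem:centre} and \ref{lem:bounded}, $\omega$ lies in one of these families with probability at least $\delta/2$. There are at most $(Q+1)^N$ pairs $(V,m)$, so $\P(\omega\in\mathcal B_{V,m})\ge e^{-CN}$ for one of them. Let $\nu$ be the law of $\omega$ conditioned on this event.

Put $q=p\log N$, and let $W_0$ maximize $q^{-|W_0|}\nu(W\supset W_0)$. Comparison with the empty set gives
\[
1\le q^{-|W_0|}\nu(W\supset W_0)\le e^{CN}(\log N)^{-|W_0|},
\]
which bounds $|W_0|$. By maximality, the law of $W\setminus W_0$ under $\nu(\,\cdot\mid W\supset W_0)$ satisfies the hypothesis of Theorem \ref{thm:spread} with $h=2\alpha N$. The set $\supp\xi_t$ includes each point independently with probability $1-\exp(-t2^{-N})\ge C_1q\log h$. So with probability at least $1/2$, its union with $W_0$ contains a member of $\mathcal B_{V,m}$.
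\end{proof}

\subsection{Planting a solution}
The constraints in $W_0$ are few, and we satisfy them outright by the choice of the prior.
\begin{lemma}\label{lem:walk}
Let $V\subset[N]$, $x_1,\dots,x_k\in\{-1,1\}^V$ and $m\in[-1,1]^V$. There is a probability measure $\pi$ on $\{-1,1\}^V$ such that $|x_a\cdot(\sigma-m)|\le C\sqrt k$ for all $a\le k$ and $\sigma\in\supp\pi$, and
\[
\E_\pi|w\cdot(\sigma-m)|^j\le\big(Cj(\log N)^2\big)^{j/2}\qquad\text{for all unit vectors $w$ and all }j\ge1 .
\]
\end{lemma}
Let $V,m,W_0$ be as in Lemma \ref{lem:core}, and let $\pi$ be given by Lemma \ref{lem:walk} for the vectors $x_V$, $x\in W_0$.

Fix a smooth probability density, compactly supported in $(-s/2,\infty)$, with mean $0$ and variance $1$. One is obtained by slightly smoothing and rescaling the centered law on $\{-s/4,4/s\}$. Let $\ell$ be its ratio to the standard Gaussian density. For $\sigma\in\{-1,1\}^V$ define
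\[
w_\sigma=\frac{\sigma-m}{\|\sigma-m\|_2},\qquad \ell_\sigma(x)=\ell(x_V\cdot w_\sigma),\qquad\psi_\sigma=\ell_\sigma-1 .
\]
For $x\in\Omega_{V,m}$ we have $g'_x(\sigma)\ge s+x_V\cdot(\sigma-m)/\sqrt N$. Since $|W_0|=o(N)$ and $\|\sigma-m\|_2\le2\sqrt N$, every $\sigma\in\supp\pi$ satisfies
\begin{equation}\label{eq:feasible}
g'_x(\sigma)\ge0\quad(x\in W_0),\qquad g'_x(\sigma)\ell_\sigma(x)\ge0\quad(x\in\Omega_{V,m}).
\end{equation}

\begin{lemma}\label{lem:kernel}
For all $\sigma,\sigma'$ we have $|\mu(\psi_\sigma\psi_{\sigma'})|\le C\big(|w_\sigma\cdot w_{\sigma'}|^3+N^{-3/2}\big)$.
\end{lemma}
Lemmas \ref{lem:walk} and \ref{lem:kernel} are proved in Section \ref{sec:planted}. We abbreviate $L^{\ell_\sigma}_{u,k}$ to $L^\sigma_{u,k}$.

\begin{cor}\label{cor:levels}
Let $\epsilon_N=C(\log N)^{-1/4}$ with $C$ large. For $u\le C_0t$, $0\le k\le D$ and any real function $\phi$ on $\{-1,1\}^V$,
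\[
\big\|\E_\pi[\phi(\sigma)L^\sigma_{u,k}]\big\|_2\le\epsilon_N^k\max|\phi| .
\]
\end{cor}
\begin{proof}
Every coordinate of $\sigma-m$ has modulus at least $1/Q$, so $\|\sigma-m\|_2\ge c\sqrt N$. For independent $\sigma,\sigma'\sim\pi$ and $k\ge1$, Lemmas \ref{lem:walk} and \ref{lem:kernel} give $\E|\mu(\psi_\sigma\psi_{\sigma'})|^k\le(Ck(\log N)^2/N)^{3k/2}$. By \eqref{eq:orth}, the square of the norm is at most $\max|\phi|^2$ times
\[
\frac{(C_0t)^k}{k!}\Big(\frac{Ck(\log N)^2}N\Big)^{3k/2}\le\Big(C(\log N)^6\sqrt{k/N}\Big)^k\le\epsilon_N^{2k}.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:main}(ii)}
Suppose that for some $\delta>0$ and infinitely many $N$, the set $\omega$ has a refutation of degree $d$ with probability at least $\delta$. We take such an $N$ and use the objects constructed above. Write $\xi=\xi_t$, $L^\sigma_k=L^\sigma_{t,k}$ and $L^\sigma_{\le D}=\sum_{k\le D}L^\sigma_k$. Let $\mathcal E$ be the event in Lemma \ref{lem:core}.

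Let $v(\sigma)$ be the vector of all monomials of degree at most $d$; its dimension is $R=N^{O(d)}$. On $\mathcal E$, choose a $V$-refutation and write $S_J=v^{\mathsf T}A_J(\xi)v$, with $A_J(\xi)$ positive semidefinite and $\tr A_J(\xi)\le B$. Put $A_J(\xi)=0$ off $\mathcal E$, and also for those $J$ that do not occur. Then for all $\xi$ and $\sigma$,
\begin{equation}\label{eq:identity}
\one_{\mathcal E}(\xi)+\sum_{J\subset\Omega_{V,m},\ |J|\le d}g'_J(\sigma)\,v(\sigma)^{\mathsf T}A_J(\xi)v(\sigma)=0 .
\end{equation}
We multiply by $L^\sigma_{\le D}(\xi)$ and average over $\xi$ and over $\sigma\sim\pi$, independently. By Corollary \ref{cor:levels}, $\E_\pi L^\sigma_{\le D}=1+o(1)$ in $L^2$. So the first term contributes at least $1/2-o(1)$. We show that the sum contributes at least $-o(1)$, which is a contradiction.

Fix $J$ and put $J_1=J\setminus W_0$. The matrix $A_J(\xi)$ vanishes unless $J_1\subset\supp\xi$. By the form of the Poisson weights,
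\[
\E\big[L^\sigma_{\le D}(\xi)A_J(\xi)\big]=(t2^{-N})^{|J_1|}\,\E\big[L^\sigma_{\le D}(\xi+\one_{J_1})\tilde A_J(\xi)\big],\qquad
\tilde A_J(\xi):=\frac{A_J(\xi+\one_{J_1})}{\prod_{x\in J_1}(\xi(x)+1)} .
\]
Again $\tilde A_J$ is positive semidefinite with trace at most $B$. Adding the points of $J_1$ multiplies \eqref{eq:gen} by $\prod_{x\in J_1}(1+z\psi_\sigma(x))$. Therefore
\[
L^\sigma_{\le D}(\xi+\one_{J_1})=\prod_{x\in J_1}\ell_\sigma(x)\cdot L^\sigma_{\le D-d}(\xi)+\sum_{D-d<k\le D}b_k(\sigma)L^\sigma_k(\xi),
\]
where $|b_k(\sigma)|\le\prod_{x\in J_1}(1+|\psi_\sigma(x)|)\le C^d$. So the contribution of $J$ equals
\[
(t2^{-N})^{|J_1|}\,\E\tr\big[\tilde A_J(K_t+F)\big],
\]
where
\begin{gather*}
K_u=\E_\pi\Big[\Phi_\sigma\sum_{k\le D-d}L^\sigma_{u,k}\Big],\qquad
\Phi_\sigma=g'_J(\sigma)\prod_{x\in J_1}\ell_\sigma(x)\cdot v(\sigma)v(\sigma)^{\mathsf T},\\
F=\sum_{D-d<k\le D}\E_\pi\big[g'_Jb_k\,vv^{\mathsf T}L^\sigma_k\big].
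\end{gather*}
By \eqref{eq:feasible}, $\Phi_\sigma$ is positive semidefinite for $\sigma\in\supp\pi$. Since $|g'_J|\le N^{O(d)}$, Corollary \ref{cor:levels}, applied to each entry, gives
\[
\|K_{C_0t}\|_2\le N^{O(d)},\qquad\|F\|_2\le N^{O(d)}2^{-D}.
\]
Proposition \ref{prop:sprinkle} now yields
\[
\E\tr\big[\tilde A_J(K_t+F)\big]\ge-B\big(\|(K_t)_-\|_2+\|F\|_2\big)\ge-B\,N^{O(d)}\exp\big(-cN/(\log N)^{15}\big).
\]
Finally, $\sum_J(t2^{-N})^{|J_1|}\le(1+|W_0|)^d(1+t)^d=N^{O(d)}$. By \eqref{eq:par}, the total contribution of the sum in \eqref{eq:identity} is at least $-o(1)$, as required.\qed

\section{Properties of the linear relaxation}\label{sec:LP}
We have $|\omega|/N\to\alpha$ in probability. Given $|\omega|=M=O(N)$, the points of $\omega$ are within total variation distance $o(1)$ of $M$ independent uniform points. So here and in Section \ref{sec:bounded} we work with an $M\times N$ matrix $X$ of independent signs, with rows $x_1,\dots,x_M$, where $M/N\to\alpha$. We use the standard bound $\|X\|_{\mathrm{op}}\le C\sqrt N$, valid with high probability and in $L^2$. In this section $\alpha$ may lie on either side of $\aLP(\kappa)$. Define
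\[
\Psi_\kappa(X)=\frac1N\min_{m\in[-1,1]^N}\big\|(\kappa\one-Xm/\sqrt N)_+\big\|_2^2\ \in\ [0,\kappa^2M/N].
\]
\begin{lemma}\label{lem:Psi}
If $\alpha<\aLP(\kappa)$, then $\Psi_\kappa(X)\to0$ in probability. If $\kappa>0$ and $\alpha>\aLP(\kappa)$, then $\Psi_\kappa(X)\ge c$ with high probability.
\end{lemma}
\begin{proof}
Let $X$ be Gaussian first. We use Gordon's inequality \cite{Go} in the form of \cite[Theorem 3]{TOH}. Let $a,b$ range over compact sets, let $\phi$ be continuous, and let the matrix $\mathbf G$ and the vectors $g,h$ have independent standard Gaussian entries. Then for every real $y$,
\[
\P\Big(\min_a\max_b\,[b\cdot\mathbf Ga+\phi(a,b)]<y\Big)\le2\,\P\Big(\min_a\max_b\,\big[\|a\|_2\,g\cdot b+\|b\|_2\,h\cdot a+\phi(a,b)\big]\le y\Big).
\]
Below, $\lambda$ ranges over the nonnegative unit vectors of $\R^M$, and $m$ over $[-1,1]^N$.

If $\alpha<\aLP(\kappa)$, choose $f$ with $\E Zf(Z)>(\alpha\E(\kappa+\|f\|Z)_+^2)^{1/2}$. Apply the inequality to $\min_\lambda\max_m\lambda\cdot(Xm/\sqrt N-\kappa\one)$. In the auxiliary problem, the choice $m_i=f(g_i)$ gives at least
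\[
\frac{g\cdot m}{\sqrt N}-\Big\|\Big(\kappa\one-\frac{\|m\|_2}{\sqrt N}h\Big)_+\Big\|_2 ,
\]
which is positive with high probability by the law of large numbers. By the minimax theorem, $\Psi_\kappa=0$ with high probability.

If $\kappa>0$ and $\alpha>\aLP(\kappa)$, apply it to $\min_m\max_\lambda\lambda\cdot(\kappa\one-Xm/\sqrt N)\le\sqrt{N\Psi_\kappa}$. With high probability the auxiliary problem equals
\[
\min_m\Big[\Big\|\Big(\kappa\one+\frac{\|m\|_2}{\sqrt N}g\Big)_+\Big\|_2+\frac{h\cdot m}{\sqrt N}\Big].
\]
Given $m$, let $f$ take the values $m_i$ on $N$ intervals of equal Gaussian measure, arranged in the order of the $h_i$. Then $\|f\|=\|m\|_2/\sqrt N$. Also $h\cdot m/N=\E Zf(Z)+o(1)$ uniformly in $m$, because the empirical law of $h$ converges in the quadratic Wasserstein distance. By \eqref{eq:aLP} and $\E(\kappa+\|f\|Z)_+^2\ge\kappa^2$, the auxiliary problem is at least $(\sqrt\alpha-\sqrt{\aLP(\kappa)}-o(1))\kappa\sqrt N$. This proves the lemma for Gaussian $X$.

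Next we show that $\E\Psi_\kappa$ changes by $o(1)$ when we pass to signs. Let $\phi(y)=\E(y+\eta Z)_+^2$ and
\[
F(X)=-\frac1\beta\log\sum_{m\in G_q^N}\exp\Big(-\beta\sum_a\phi(\kappa-x_a\cdot m/\sqrt N)\Big).
\]
In both models, $|\E F/N-\E\Psi_\kappa|\le C(1/q+\eta^2)+(\log q)/\beta$. The third derivative of $F$ in an entry of row $a$ is at most $C_{\beta,\eta}N^{-3/2}$ times the Gibbs average of $1+\phi'(\kappa-x_a\cdot m/\sqrt N)^3$. As $\phi$ and $\phi'$ are increasing, this average can only grow if row $a$ is removed from the Gibbs weights. The weights are then independent of $x_a$, so the expectation is bounded. Lindeberg's replacement of the $MN$ entries thus changes $\E F$ by $O_{\beta,\eta}(\sqrt N)$. Let $N\to\infty$, then $\beta\to\infty$, then $q\to\infty$ and $\eta\to0$.

Finally, adding row $a$ raises $N\Psi_\kappa$ by at most $(\kappa-x_a\cdot m/\sqrt N)_+^2$, where $m$ is a minimizer for the other rows. The Efron--Stein inequality gives $\operatorname{Var}\Psi_\kappa=O(1/N)$, and the lemma follows.
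\end{proof}

\begin{proof}[\bf Proof of Lemma \ref{lem:centre}]
For $\lambda\in\R^M$ put $a(\lambda)=\|X^{\mathsf T}\lambda\|_1/\sqrt N$. We first recall the proof of the Kashin-type estimate that, with high probability,
\begin{equation}\label{eq:kashin}
a(\lambda)+\|\lambda\|_1\ge c\sqrt N\|\lambda\|_2\qquad\text{for all }\lambda .
\end{equation}
Fix a small $\eta>0$. It suffices to treat unit vectors with $\|\lambda\|_1\le\eta\sqrt N$. Such a vector is within $\sqrt\eta$ of one with $\lceil\eta N\rceil$ nonzero entries. Hence it is within $3\sqrt\eta$ of a fixed set of $\exp(O(\eta\log(1/\eta))N)$ unit vectors. For a fixed unit vector $\lambda'$, the Paley--Zygmund and Chernoff inequalities give $a(\lambda')\ge c\sqrt N$ with probability $1-e^{-cN}$. A union bound, together with $a(\lambda-\lambda')\le C\sqrt N\|\lambda-\lambda'\|_2$, proves \eqref{eq:kashin}.

By continuity there is $\kappa'>\kappa$ with $\alpha<\aLP(\kappa')$. Testing against the minimizer in $\Psi_{\kappa'}$ shows that
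\[
a(\lambda)-\kappa'\|\lambda\|_1\ge-o(\sqrt N)\|\lambda\|_2\qquad\text{for all }\lambda\ge0 .
\]
Add $1-\theta$ times this inequality to $\theta$ times \eqref{eq:kashin}, where $\theta\in(0,1)$ satisfies $\theta(1+\kappa')\le\kappa'-\kappa$. We obtain $a(\lambda)-\kappa\|\lambda\|_1\ge c\sqrt N\|\lambda\|_2$ for $\lambda\ge0$.

Deleting any $n$ columns lowers $a(\lambda)$ by at most $C\sqrt n\|\lambda\|_2$. Since $\|\lambda\|_1\le\sqrt M\|\lambda\|_2$, the minimax theorem gives a constant $c_1\in(0,1)$ and, for every $V$, a point $m'\in[-1,1]^V$ with $(x_a)_V\cdot m'\ge(\kappa+c_1)\sqrt N$ for all $a$. The point $(1-1/Q)m'$ lies in a cube of side $2/Q$ with vertices in $G_Q^V$. By Lemma \ref{lem:walk}, rescaled to this cube, one of the vertices $m$ satisfies $(x_a)_V\cdot m\ge(\kappa+c_1-C/Q)\sqrt N$ for all $a$. Take $s=c_1/4$ and $Q$ large.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:main}(i)]
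Note that $1\pm\sigma_i=(1\pm\sigma_i)^2/2$ on $\Sigma_N$. Suppose first that $\kappa>0$. By Lemma \ref{lem:Psi} and linear programming duality, with high probability there is $\lambda\ge0$ such that $b=X^{\mathsf T}\lambda/\sqrt N$ has $\|b\|_1<\kappa\|\lambda\|_1$. Then
\[
\sum_a\lambda_ag_{x_a}(\sigma)+\sum_i|b_i|\big(1-\operatorname{sgn}(b_i)\sigma_i\big)=\|b\|_1-\kappa\|\lambda\|_1<0
\]
is a refutation, after scaling.

Now let $\kappa=0$ and $\alpha>2$. We claim that with high probability $\{m:Xm\ge0\}=\{0\}$. By Farkas' lemma, $\sigma_1$ and $-\sigma_1$ are then both nonnegative combinations of the $g_{x_a}$. Substituting them in $(1-\sigma_1)\sigma_1+(1+\sigma_1)(-\sigma_1)=-2$ gives a refutation.

To prove the claim, choose $\epsilon$ small and then $k$ large. For each set $A$ of fewer than $N$ linearly independent rows, pick by a fixed rule a nonzero vector $m(A)$ orthogonal to them. The following hold with high probability.
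\begin{enumerate}
\item[(a)] Every $m$ has $x_a\cdot m\le0$ for more than $\epsilon N$ rows. Indeed, by symmetry and the count of regions in \cite{Co}, any $M'$ given rows lie in an open half space with probability at most $\P(\Bin(M'-1,1/2)<N)$. This is at most $e^{-cN}$ for $M'\ge M-\epsilon N$, and we take a union bound.
\item[(b)] Every $m\ne0$ with at most $k$ nonzero entries has $x_a\cdot m<0$ for some $a$. Indeed, every sign pattern occurs on every set of $k$ columns.
\item[(c)] If $m(A)$ has more than $k$ nonzero entries, then fewer than $\epsilon N$ rows outside $A$ are orthogonal to it. Indeed, each such row is orthogonal to it with probability at most $k^{-1/2}$ by \cite{Er}, and $4^Mk^{-\epsilon N/2}\to0$.
\end{enumerate}
If the cone $\{Xm\ge0\}$ is nontrivial, it contains one of the vectors $\pm m(A)$: use a kernel vector if there is one, and an extreme ray otherwise. By (b) and (c), this vector has positive inner product with all but $\epsilon N$ rows outside $A$. A small perturbation makes its inner products with the rows in $A$ positive too, contradicting (a).
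\end{proof}

\section{Properties of the planted model}\label{sec:planted}
\begin{proof}[\bf Proof of Lemma \ref{lem:walk}]
We run the walk of Lovett and Meka \cite{LM} in continuous time, starting from $m$. Call a coordinate \emph{free} while it lies in $(-1,1)$. Consider a phase that starts at $z$ with $h\ge1$ free coordinates. Put $b=0$ if $k\le h/8$, and $b=4\sqrt{h\log(16k/h)}$ otherwise. For $8$ units of time, let $Y$ move as a standard Brownian motion in the subspace of vectors that are supported on the free coordinates and orthogonal to all tight $x_a$. Here $x_a$ is \emph{tight} once $|x_a\cdot(Y-z)|$ has reached $b$.

The quadratic variation of $x_a\cdot Y$ during the phase is at most $8h$. So for $b>0$, each $x_a$ becomes tight with probability at most $2e^{-b^2/(16h)}=h/(8k)$. In both cases the expected number of tight vectors is at most $h/8$. The expected increase of $\|Y\|_2^2$ is at most $h$, and it is at least $8$ times the expected final dimension of the subspace. Hence the expected final number of free coordinates is at most $h/4$. With probability at least $1/2$ the phase \emph{succeeds}, meaning that at most $h/2$ free coordinates remain.

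Repeat until a phase fails or no free coordinate is left. There are at most $1+\log_2N$ phases, so all of them succeed with probability at least $1/(2N)$. Let $\pi$ be the law of the endpoint conditioned on this event. As $h$ at least halves each time, the values of $b$ sum to at most $C\sqrt k$.

For a unit vector $w$, the martingale $w\cdot Y$ has total quadratic variation at most $C\log N$. Thus $\pi(|w\cdot(\sigma-m)|>y)\le4N\exp(-y^2/(C\log N))$, which gives the moment bound.
\end{proof}

\begin{proof}[\bf Proof of Lemma \ref{lem:kernel}]
Write $w=w_\sigma$, $w'=w_{\sigma'}$ and $\rho=w\cdot w'$. All entries of $w$ and $w'$ are $O(N^{-1/2})$. The function $\psi=\ell-1$ has bounded derivatives of all orders. By the choice of $\ell$, its Hermite coefficients of orders $0,1,2$ vanish; equivalently, $\E\psi^{(j)}(Z)=0$ for $j\le2$. So if $Z,Z'$ are standard Gaussians with correlation $\rho$, the Hermite expansion gives
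\begin{equation}\label{eq:gauss}
\E\psi(Z)\psi(Z')=O(|\rho|^3),\qquad\E\psi^{(j)}(Z)\psi^{(4-j)}(Z')=O(|\rho|)\quad(0\le j\le4).
\end{equation}
Let $F(y,y')=\psi(y)\psi(y')$. In $\E F(x_V\cdot w,x_V\cdot w')$, replace the signs by Gaussians one at a time. The first three moments agree, so the $i$-th replacement changes the expectation by
\[
\tfrac1{12}\E\big[(w_i\partial_1+w_i'\partial_2)^4F(Y_i)\big]+O(N^{-5/2}),
\]
where $Y_i\in\R^2$ is the current sum without its $i$-th term. By the ordinary Lindeberg estimate, the expectation of each fourth derivative of $F$ at $Y_i$ is within $O(N^{-1/2})$ of its expectation at $(Z,Z')$. Summing over $i$ and using \eqref{eq:gauss}, we get
\[
\mu(\psi_\sigma\psi_{\sigma'})=O\big(|\rho|^3+|\rho|/N+N^{-3/2}\big).
\]
Since $|\rho|/N\le|\rho|^3+N^{-3/2}$, the lemma follows.
\end{proof}

\section{Proof of Lemma \ref{lem:bounded}}\label{sec:bounded}
We will average a refutation over those values of $n$ coordinates that harm no constraint. The point is that no polynomial of low degree can be very small on all of these values. For $I\subset[N]$ with $|I|=n$, let
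\[
\mathcal T_I=\{\tau\in\{-1,1\}^I:(x_a)_I\cdot\tau\ge-s\sqrt N\text{ for all }a\}.
\]
Below, $\E_\tau$ is the uniform average over $\{-1,1\}^I$, and $\tau_A=\prod_{i\in A}\tau_i$.

\begin{lemma}\label{lem:norming}
For each $I$, with probability at least $1-N^{-3d}$, every polynomial $f$ of degree at most $d$ satisfies $\E_\tau[\one_{\mathcal T_I}f^2]\ge e^{-n}\E_\tau f^2$.
\end{lemma}
\begin{proof}
Only the columns in $I$ matter, so we regard $X$ as an $M\times n$ matrix. Put $k=\lfloor N/(\log N)^{18}\rfloor$. We construct a signed density that is supported on the good configurations and agrees with the uniform density up to Fourier weight $k$.

\smallskip\noindent\emph{One row.} For uniform $x\in\{-1,1\}^n$ let $y=\sum_ix_i$. This variable takes values in two residue classes modulo $4$, and the class determines $\prod_ix_i$. Let $\mathcal P_j$ be the space of functions of $y$ that agree on each class with a polynomial of degree at most $j$. We claim that
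\begin{equation}\label{eq:remez}
\|F\|_2\le C^{j+1}n^{1/4}\|F\one_{\{y\ge0\}}\|_2\qquad(F\in\mathcal P_j,\ j\le k).
\end{equation}
We may assume $j\ge1$. In each class choose $j+1$ equally spaced nodes in $[0,C\sqrt{jn}]$, with spacing at least $\sqrt{n/j}$. Each node has probability at least $e^{-Cj}/\sqrt n$, so the values of $|F|$ at the nodes are at most $C^jn^{1/4}\|F\one_{\{y\ge0\}}\|_2$. By Lagrange interpolation, $|F(y)|$ is at most $C^j(1+|y|/\sqrt{jn})^j$ times the largest of these values. Since $\E y^{2j}\le(2jn)^j$, this proves \eqref{eq:remez}.

We have $\P(y<-s\sqrt N)\le e^{-s^2N/(2n)}\le N^{-100}$. So by \eqref{eq:remez}, there is a constant $C_2$ such that
\[
\big|\E[F\one_{\{y<-s\sqrt N\}}]\big|\le N^{-10}C_2^j\|F\one_{\{y\ge0\}}\|_2\qquad(F\in\mathcal P_j).
\]
Hence this linear functional is represented by a function $r_j(y)$, supported on $\{y\ge0\}$, with $\|r_j\|_2\le N^{-10}C_2^j$. Put $\chi_j=\one_{\{y\ge-s\sqrt N\}}+r_j$. Then $\E[\chi_jF]=\E F$ for $F\in\mathcal P_j$. Define the \emph{weight} of $A\subset[n]$ to be $\min(|A|,n-|A|)$. If it is at most $j$, the symmetrization of the character $x_A$ lies in $\mathcal P_j$, and so $\hat\chi_j(A)=\one_{\{A=\varnothing\}}$.

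\smallskip\noindent\emph{All rows.} Let $\gamma_0=\chi_0$ and $\gamma_j=\chi_j-\chi_{j-1}$, and define
\[
\Gamma(X)=\sum_{j_1+\dots+j_M\le k}\ \prod_a\gamma_{j_a}(x_a).
\]
This function vanishes unless every row sum is at least $-s\sqrt N$. Moreover,
\[
\|\Gamma\|_2\le(2C_2)^k\Big(\sum_{j\le k}(2C_2)^{-j}\|\gamma_j\|_2\Big)^M\le2(2C_2)^k .
\]
Index the characters of $X$ by tuples $\mathbf A=(A_1,\dots,A_M)$, and let $e_a$ be the weight of $A_a$. We have $\hat\gamma_j(A_a)=0$ for $j>e_a$. So if $\sum_ae_a\le k$, the restriction on the $j_a$ is automatic, and
\[
\hat\Gamma(\mathbf A)=\prod_a\hat\chi_{e_a}(A_a)=\one_{\{\text{all }A_a=\varnothing\}} .
\]

Let $\Gamma_\tau(X)$ be the value of $\Gamma$ after multiplying the $i$-th column by $\tau_i$ for each $i$. It vanishes unless $\tau\in\mathcal T_I$. For any $A\subset[n]$, the function $\E_\tau[\tau_A(\Gamma_\tau-1)]$ retains exactly those Fourier terms of $\Gamma-1$ for which $A_1\triangle\cdots\triangle A_M=A$. The coefficient $\hat\Gamma(\mathbf A)$ depends only on the sizes $|A_a|$. We therefore bound the probability of this equation for independent uniform sets of given sizes with $\sum_ae_a>k$.

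After taking complements, we may assume that $|A_a|=e_a\le n/2$. Draw the elements of each set one by one, and condition on all but $k$ of the draws. Each remaining draw, given the earlier ones, is uniform on at least $n/2$ elements. The symmetric difference of these $k$ draws must be a prescribed set, necessarily of size at most $k$. So at least half of them must land in that set or repeat an earlier one of the $k$ draws. This has probability at most $2^k(4k/n)^{k/2}$. Consequently
\begin{equation}\label{eq:high}
\big\|\E_\tau[\tau_A(\Gamma_\tau-1)]\big\|_2\le(16k/n)^{k/4}\|\Gamma\|_2 .
\end{equation}

\smallskip\noindent\emph{Conclusion.} Let $\mathcal E$ be the event that the assertion of the lemma fails. On $\mathcal E$ choose a violating $f=f_X$ with $\E_\tau f^2=1$, and put $f_X=0$ otherwise. Then $f^2\le N^d$ pointwise. Also $f^2$ has at most $N^{2d}$ nonzero Fourier coefficients in $\tau$, each of modulus at most $1$. By the Cauchy--Schwarz inequality and \eqref{eq:high},
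\[
\P(\mathcal E)=\E\E_\tau[f^2\Gamma_\tau]-\E\E_\tau[f^2(\Gamma_\tau-1)]
\le2(2C_2)^k\Big[(N^de^{-n})^{1/2}+N^{2d}(16k/n)^{k/4}\Big].
\]
Since $d\log N=o(k)$ and $k=o(n)$, this is at most $N^{-3d}$.
\end{proof}

We can now prove Lemma \ref{lem:bounded}. For each $A\subset[N]$ with $|A|\le d$, fix a set $I(A)\supset A$ of size $n$. With high probability, Lemma \ref{lem:norming} holds for all these sets at once. Assume this, and take a refutation of degree $d$.

Write each $S_J$ as a sum of $N^{O(d)}$ squares, and let $T$ be the sum of the averages of the $S_J$. Among all the polynomials $f$ being squared and all sets $A$, choose a pair that maximizes $(4N)^{|A|}|\hat f(A)|$. Put $b=\hat f(A)$, so that $b^2\ge TN^{-O(d)}$. Let $I=I(A)$ and $V=[N]\setminus I$, and write points of $\Sigma_N$ as $(\tau,\sigma)$ accordingly. Then
\[
g_x(\tau,\sigma)=g'_x(\sigma)+r_x(\tau),\qquad r_x(\tau)=2s+x_I\cdot\tau/\sqrt N,
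\]
and $r_x(\tau)\in[s,N]$ for $x\in\omega$ and $\tau\in\mathcal T_I$. Expand the products $g_J$ in \eqref{eq:ref}, multiply by $\one_{\mathcal T_I}$, and average over $\tau$. This gives
\begin{equation}\label{eq:averaged}
\sum_Jg'_JS'_J=-\E_\tau\one_{\mathcal T_I}\le0,
\end{equation}
where the $S'_J$ are sums of squares whose averages add up to at most $(1+N)^dT$.

Write $F\succeq F'$ if $F-F'$ is a sum of squares of polynomials in $\sigma$ of degree at most $d$. Let $f_A(\sigma)$ be the coefficient of $\tau_A$ in $f$. Lemma \ref{lem:norming} is an inequality between quadratic forms in the coefficients of a polynomial, so
\[
S'_\varnothing\succeq s^d\,\E_\tau[\one_{\mathcal T_I}f^2]\succeq s^de^{-n}f_A^2 .
\]
By the choice of $A$, we have $f_A=b(1+h)$, where the moduli of the coefficients of $h$ sum to at most $(1+\frac1{4N})^N-1<0.3$. Since $1\pm\sigma_{A'}\succeq0$ for every monomial $\sigma_{A'}$ of $h$, it follows that $f_A^2\succeq b^2(1+2h)\succeq0.4\,b^2$.

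We may therefore subtract the constant $0.4\,s^de^{-n}b^2$ from $S'_\varnothing$ and from the right side of \eqref{eq:averaged}. After scaling the right side to $-1$, the averages add up to at most $N^{O(d)}e^n\le B$. This is a $V$-refutation.\qed

\section{Proof of Proposition \ref{prop:sprinkle}}\label{sec:sprinkle}
We test $K_u$ against its own negative part and then let more points arrive. The test function splits into a square of low degree, on which $K$ is nonnegative, and small positive semidefinite remainders, which are charged to the negative part at later times.

Put $\Lambda=e^{80}$, $B_0=\|K_{2\Lambda t}\|_2$ and $\Delta(u)=\|(K_u)_-\|_2$. Since $K_u$ is a martingale, $\Delta(u)\le\|K_u\|_2\le B_0$ for $u\le2\Lambda t$. Let $r$ be the largest integer with $8000r^22^r\le D$. We may assume $r\ge1$, as the proposition is trivial for bounded $D$. Fix $u\in[t,2t]$ and set
\[
P_i=2^{i-r}(1-1/\Lambda),\qquad u_i=u/(1-P_i)\qquad(0\le i\le r),
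\]
so that $u<u_0<\dots<u_r=\Lambda u$. We will prove that
\begin{equation}\label{eq:delay}
\Delta(u)\le0.7\,\Delta(u_0)+\sum_{i=1}^re^{-7\cdot2^i}\Delta(u_i)+8R^42^{-D/2}B_0 .
\end{equation}

This implies the proposition. Indeed, let $\beta=2^r/810$, and let $\Delta^*$ be the supremum of $(2t/u)^\beta\Delta(u)$ over $[t,2\Lambda t]$. On $[2t,2\Lambda t]$ this function is at most $B_0$. By convexity $\log(u_i/u)\le81P_i$, so $(u_i/u)^\beta\le e^{2^i/10}$. Hence on $[t,2t]$ the function is at most $0.8\Delta^*+8R^4B_0$, by \eqref{eq:delay}. It follows that $\Delta^*\le40R^4B_0$ and $\Delta(t)\le40R^42^{-\beta}B_0$. Finally, $\beta$ is of order $D/(\log D)^2$.

\subsection{Decomposing the test function}
Consider the arrivals up to time $u_r$, recording of each time only which of the windows $(0,u],(u,u_0],\dots,(u_{r-1},u_r]$ contains it. This is a finite family of independent Poisson variables. Its $L^2$ space is the orthogonal sum of the chaoses. The $k$-th chaos consists of polynomials of degree $k$, and it is identified with the $k$-th symmetric tensor power of the space of functions of a point and a window \cite[Chapter 18]{LP}. Write $F^{=k}$ for the component of $F$ in it.

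Let $\mathcal A_i$ be the orthogonal projection which averages a function of time over $(0,u_i]$ and leaves it unchanged afterwards. Let $\mathcal Z_i$ act on the $k$-th chaos as the sum of $1-\mathcal A_i$ over the $k$ tensor factors. The $\mathcal A_i$ are nested, so the $\mathcal Z_i$ commute, and they have integer spectrum. We use two further properties.
\begin{enumerate}
\item[(a)] The operator $e^{-y\mathcal Z_i}$ resamples the time of each arrival in $(0,u_i]$ uniformly in that interval, independently with probability $1-e^{-y}$. This is immediate on products of the form \eqref{eq:gen}, with $\psi$ depending on the window. So for $j\ge i$, the spectral projections of $\mathcal Z_i$ act as orthogonal projections conditionally on $\xi_{u_j}$, that is, on the finite space of assignments of the arrivals to windows.
\item[(b)] On a function of $\xi_u$ in the $k$-th chaos, the normalized spectral measure of $\mathcal Z_i$ is $\Bin(k,P_i)$. Indeed, its kernel depends on the times only through $\one_{(0,u]}^{\otimes k}$, and $\mathcal A_i$ retains the fraction $u/u_i=1-P_i$ of the squared norm of $\one_{(0,u]}$.
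\end{enumerate}

Let $\lambda=1000r^22^r$, $z_0=0$, and $z_i=\lambda(1+i/r)P_i$ for $i\ge1$. Define the projections
\[
\Pi_i=\one\{\mathcal Z_j\le z_j\text{ for all }j<i,\ \mathcal Z_i>z_i\},\qquad\Pi_*=\one\{\mathcal Z_j\le z_j\text{ for all }j\le r\},
\]
which sum to the identity. They act on matrices entry by entry. For a matrix-valued function $F$ of the arrivals up to time $u_i$, put
\[
\|F\|_{q,i}=\big\|\E[FF^*\mid\xi_{u_i}]^{1/2}\big\|_q\qquad(2\le q\le\infty).
\]
This is the $L^q$ Schatten norm of the block row formed by the values of $F$ on the different assignments, each weighted by the square root of its conditional probability. So H\"older's inequality and the Riesz--Thorin theorem apply to these norms \cite{PX}. For a function $F$ of $\xi_u$, property (a) and Jensen's inequality give
\begin{equation}\label{eq:contract}
\|\Pi_iF\|_{q,i}\le\|F\|_q,\qquad\|\Pi_*F\|_{q,r}\le\|F\|_q .
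\end{equation}

Now let $U=(K_u)_-^{1/2}$, so that $\|U\|_4^2=\Delta(u)$. Put $U_i=\Pi_iU$ and $U_*=\Pi_*U$. By the martingale property, $\Delta(u)^2=-\E\tr(K_{u_r}UU^{\mathsf T})$. When we expand $U$, the cross terms vanish by (a). Since $U_i$ depends only on the arrivals up to time $u_i$,
\[
-\E\tr(K_{u_r}U_iU_i^{\mathsf T})=-\E\tr\big(K_{u_i}\E[U_iU_i^{\mathsf T}\mid\xi_{u_i}]\big)\le\Delta(u_i)\|U_i\|_{4,i}^2 .
\]
Therefore
\begin{equation}\label{eq:split}
\Delta(u)^2\le\sum_{i=0}^r\Delta(u_i)\|U_i\|_{4,i}^2-\E\tr(K_{u_r}U_*U_*^{\mathsf T}).
\end{equation}

\subsection{Estimating the pieces}
\emph{The first piece.} Here we use that $U$ is positive semidefinite. Let $W=\E[U\mid\xi_{u_0}]$ and $Y=\E[U^2\mid\xi_{u_0}]$. Then $U_0=U-W$ and $\|U_0\|_{4,0}^2=\|Y-W^2\|_2$. The Cauchy--Schwarz and H\"older inequalities give
\begin{align*}
\|Y\|_2^2=\E\tr(U^{1/2}YU^{3/2})&\le\big(\E\tr Y^{3/2}W\big)^{1/2}\big(\E\tr Y^{1/2}U^3\big)^{1/2}\\
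&\le\|Y\|_2\,\|W\|_4^{1/2}\|U\|_4^{3/2}.
\end{align*}
Both $Y-W^2$ and $W^2$ are positive semidefinite, so
\[
\|Y-W^2\|_2^2\le\|Y\|_2^2-\|W\|_4^4\le\|W\|_4\|U\|_4^3-\|W\|_4^4\le0.49\|U\|_4^4 ,
\]
because $w-w^4\le0.49$ for all $w\ge0$. Thus
\begin{equation}\label{eq:first}
\|U_0\|_{4,0}^2\le0.7\,\Delta(u).
\end{equation}

\smallskip\noindent\emph{The intermediate pieces.} Let $1\le i\le r$. By (b), the squared $L^2$ norm of the operator $\Pi_i$ on functions of $\xi_u$ is at most
\[
\sup_k\ \min\big\{\P(\Bin(k,P_{i-1})\le z_{i-1}),\ \P(\Bin(k,P_i)>z_i)\big\}.
\]
If $k\ge\lambda(1+(i-\frac12)/r)$ we apply Chernoff's inequality to the first probability, and otherwise to the second. In both cases the relative deviation is at least $1/(4r)$, and we get the bound $\exp(-\lambda P_i/(64r^2))\le e^{-14\cdot2^i}$. Interpolating with \eqref{eq:contract} at $q=\infty$ gives
\begin{equation}\label{eq:middle}
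\|U_i\|_{4,i}^2\le e^{-7\cdot2^i}\Delta(u).
\end{equation}

\smallskip\noindent\emph{The last piece.} We first bound the chaos projections on $L^8$, following Pisier \cite{Pi}. The map $F\mapsto\sum_ke^{-yk}F^{=k}$ is the Ornstein--Uhlenbeck semigroup of the Poisson process, which is a symmetric Markov semigroup. By Stein's interpolation argument \cite[Chapter III]{St}, it is a contraction on $L^8$ for complex $y$ with $|\arg y|<\pi/8$. Integrating over $y=8+\mathrm i\theta$, $|\theta|\le\pi$, shows that $F\mapsto F^{=k}$ has norm at most $e^{8k}$ on scalar $L^8$. On matrices its norm is therefore at most $R^2e^{8k}$.

Let $k>D/2$, so that $k\ge2z_r$. Consider the map $F\mapsto\Pi_*F^{=k}$ on functions of $\xi_u$. By (b), its squared $L^2$ norm is at most $\P(\Bin(k,1-1/\Lambda)\le k/2)\le2^k\Lambda^{-k/2}$. By \eqref{eq:contract}, its norm from $\|\cdot\|_8$ to $\|\cdot\|_{8,r}$ is at most $R^2e^{8k}$. Interpolation gives
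\[
\|\Pi_*U^{=k}\|_{4,r}\le(2^k\Lambda^{-k/2})^{1/6}(R^2e^{8k})^{2/3}\|U\|_4\le R^22^{-k}\|U\|_4 .
\]
So $U'=\sum_{k\le D/2}\Pi_*U^{=k}$ satisfies $\|U_*-U'\|_{4,r}\le2R^22^{-D/2}\|U\|_4$.

The entries of $U'U'^{\mathsf T}$ are polynomials of degree at most $D$. When $K_{u_r}$ is tested against this matrix, each truncated likelihood ratio may therefore be replaced by the full one, which is nonnegative. As the $\Phi_\sigma$ are positive semidefinite, $\E\tr(K_{u_r}U'U'^{\mathsf T})\ge0$. By H\"older's inequality and \eqref{eq:contract},
\begin{equation}\label{eq:last}
-\E\tr(K_{u_r}U_*U_*^{\mathsf T})\le B_0\|U_*-U'\|_{4,r}\big(\|U_*\|_{4,r}+\|U'\|_{4,r}\big)\le8R^42^{-D/2}B_0\,\Delta(u).
\end{equation}
Substituting \eqref{eq:first}, \eqref{eq:middle} and \eqref{eq:last} into \eqref{eq:split} gives \eqref{eq:delay}, and the proposition is proved.\qed

\end{document}
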